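\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[matrix,arrow]{xy}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmIntr}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{remIntr}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_2}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sW}{\mathcal W}
\newcommand{\An}{\mathbf{An}}
\newcommand{\Sf}{\mathcal S^{\mathrm{fin}}}
\newcommand{\Spf}{\mathbf{Sp}^{\mathrm{fin}}}
\newcommand{\Syn}{\mathbf{Syn}}
\newcommand{\Fil}{\mathbf{Fil}}
\newcommand{\SH}{\mathcal{SH}^{\mathrm{an}}}
\newcommand{\SHe}{\mathcal{SH}^{\mathrm{eff}}}
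\newcommand{\DM}{DM^{\mathrm{an}}}
\newcommand{\MM}{MM^{\mathrm{an}}}
\newcommand{\tM}{\widetilde M}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\colim}{\operatorname*{colim}}

\begin{document}

\title{Motives of real analytic spaces and the Adams spectral sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Totaro has asked for a theory of mixed motives underlying his weight filtration on the mod $2$ cohomology of real analytic spaces. We determine the universal such theory:
\begin{thmIntr}
The stable homotopy theory of compact real analytic manifolds, subject to blow-up excision and invertibility of the projective line, is equivalent to the category of $\F$-synthetic spectra.
\end{thmIntr}
From this we obtain an $\F$-linear abelian category of mixed motives. The motive of a compactified real analytic space carries exactly the same information as its weight spectral sequence.
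\end{abstract}

\tableofcontents

\section*{Introduction}

B.~Totaro \cite[\S2]{To02} found a counterpart of Deligne's weight filtration in real analytic geometry. Using the methods of Gillet--Soul\'e \cite{GS96} and Guill\'en--Navarro Aznar \cite{GN02}, he defined a weight filtration on the compactly supported $\F$-cohomology of a compactified real analytic space. It comes from a spectral sequence which need not degenerate. In the same address he asked for an $\F$-linear abelian category of mixed motives of such spaces, from which the filtered cohomology can be read off. He suggested that a motive should contain little more than the weight spectral sequence from its second page on, perhaps with an action of the Steenrod algebra, and he hoped for a classification in low dimensions.

To test this suggestion one needs a definition of motives that does not presuppose the answer, so we take the universal one. Let $\SH$ be the initial presentably symmetric monoidal stable $\infty$-category receiving a symmetric monoidal functor $M$ from the ordinary category of compact real analytic manifolds, such that $M$ is additive, $M$ satisfies excision for blow-ups, and the reduced motive $T$ of the real projective line is invertible. The axioms are modelled on those of Annala--Hoyois--Iwasa \cite{AHI25} for schemes. We impose no homotopy invariance and no descent for open covers, and the axioms do not mention the prime $2$.

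On the other side we have Pstr\k{a}gowski's category $\Syn$ of $\F$-synthetic spectra \cite{Ps23}, with its functor $\nu$ from spectra. It is a one-parameter deformation of spectra whose special fiber is governed by the Steenrod algebra, and it encodes the mod $2$ Adams spectral sequence.

\begin{thmIntr}
The functor $X\mapsto\nu\Sigma^\infty_+X$ induces a symmetric monoidal equivalence $\SH\simeq\Syn$.
\end{thmIntr}

Over a field of characteristic zero, motivic cohomology is the zero slice of the sphere spectrum \cite{Vo04}. We therefore define the triangulated category of motives $\DM$ as the category of modules over the zero slice of the unit of $\SH$. Computing it answers Totaro's question in all dimensions.

\begin{thmIntr}
The compact objects of $\DM$ form the bounded derived category of the $\F$-linear abelian category $\MM$ of finitely generated graded $\F[\tau]$-modules. A compactified real analytic space $X$ has mixed motives $h_n(X)\in\MM$, which determine $H^n_c(X,\F)$ with its weight filtration. Two such spaces have isomorphic motives in $\DM$ if and only if their weight spectral sequences are isomorphic from the second page on.
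\end{thmIntr}

\begin{remIntr}
The Steenrod algebra enters one level higher. The motive in $\SH$ of a compact manifold remembers its stable homotopy type, and its reduction modulo $\tau$ is its homology as a Steenrod comodule; see Corollary~\ref{cor:Adams}.
\end{remIntr}

For real algebraic varieties, the weight filtration was developed in detail by McCrory--Parusi\'nski \cite{MP11}, who extended it to arc-symmetric sets. Ruimy \cite{Ru25} has derived it from the weight structure on Voevodsky motives over $\R$. These works construct realizations and do not determine a category of analytic motives.

Synthetic spectra have been related to motivic spectra over $\R$ before. Burklund--Hahn--Senger \cite[\S7.3]{BHS20} construct a functor from Artin--Tate spectra to a completion of $\Syn$. Haine--Pstr\k{a}gowski \cite{HP23} lift the complex weight filtration to $MU$-synthetic spectra and sketch a real analog. The closest result to ours is due to Tanania \cite{Ta25}, who identifies $\Syn$ with the cellular part of the isotropic localization of $\mathcal{SH}(\R)$. Our theorem describes the whole analytic category, with no completion and no passage to cellular objects, and its proof does not use motivic homotopy theory of schemes.

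In \S\ref{sec:htpy} we show that homotopy invariance follows from the axioms, and in \S\ref{sec:spectra} we extend $M$ to finite spectra. In \S\ref{sec:main} we use Thom's splitting of $MO$ into Eilenberg--MacLane spectra to show that blow-ups account for all surjections on mod $2$ homology, which gives the first theorem. The second is proved in \S\ref{sec:motives}.

\section{Preliminaries}

We write $\Sf$, $\Sf_*$ and $\Spf$ for the $\infty$-categories of finite spaces, finite pointed spaces and finite spectra. Pushouts are homotopy pushouts, and cofibers are written as quotients. Homology has coefficients in $\F$. We write $\map$ for mapping spectra and $A_{\ge w}$ for connective covers. The letter $\sC$ denotes a presentably symmetric monoidal stable $\infty$-category, with unit $\one$. If two squares in a stable $\infty$-category are pasted together, and two of the three resulting squares are cocartesian, then so is the third. We refer to this as \emph{pasting}.

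Let $\An$ be the category of compact real analytic manifolds without boundary and analytic maps, with the cartesian monoidal structure. Components may have different dimensions. Projective spaces and projective bundles are real; in particular $\P^1=\R\cup\{\infty\}$.

Every $Y\in\An$ embeds analytically in some $\R^N$ \cite{Mo58}. It follows that $Y$ is an analytic retract of an open subset of $\R^N$, and that analytic functions are dense in the continuous functions on $Y$. A closed smooth manifold together with a closed submanifold is diffeomorphic to an analytic pair \cite[Chapters 2 and 4]{Hi76}. Every finite complex is a retract of an object of $\An$, namely the double of a regular neighborhood.

\begin{definition}
A symmetric monoidal functor $M\colon\An\to\sC$ is \emph{motivic} if the following hold.
\begin{enumerate}
\item[(M1)] $M$ preserves finite coproducts.
\item[(M2)] If $X'\to X$ is the blow-up along a closed submanifold $Z$ of positive codimension, with exceptional divisor $E$, then $M$ sends the square
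\begin{equation}\label{eq:square}
\vcenter{\xymatrix{E\ar[r]\ar[d]&X'\ar[d]\\ Z\ar[r]&X}}
\end{equation}
to a cocartesian square.
\item[(M3)] The object $T=M(\P^1)/M(\infty)$ is invertible.
\end{enumerate}
We let $M\colon\An\to\SH$ be the initial motivic functor. It is obtained by localizing presheaves of spectra on $\An$ so that (M1) and (M2) hold, and then inverting $T$ as in \cite[\S2]{Ro15}.
\end{definition}

\begin{definition}
A cofiber sequence $A\to Q\to P$ of finite spectra is \emph{$H$-exact} if $H_*Q\to H_*P$ is onto. A functor $N\colon\Spf\to\sC$ is \emph{$H$-exact} if it preserves finite sums and sends $H$-exact sequences to cofiber sequences.
\end{definition}

By \cite[\S\S2 and 4.1]{Ps23}, $\Syn$ is the category of presheaves of spectra on $\Spf$ which send finite sums to products and $H$-exact sequences to fiber sequences. Its tensor product is induced by Day convolution, and $\nu P$ is the localization of the presheaf $\map(-,P)_{\ge0}$. The objects $\nu P$, $P\in\Spf$, are compact dualizable generators. The universal property of Day convolution turns this description into the following statement.

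\begin{theorem}\label{thm:Syn}
Restriction along $\nu$ identifies the colimit preserving symmetric monoidal functors $\Syn\to\sC$ with the $H$-exact symmetric monoidal functors $\Spf\to\sC$.
\end{theorem}

\begin{lemma}\label{lm:easy}
If $N\colon\Spf\to\sC$ is $H$-exact and symmetric monoidal, then $X\mapsto N(\Sigma^\infty_+X)$ is motivic.
\end{lemma}

\begin{proof}
Axiom (M1) is clear. Axiom (M3) holds because $T=N(S^1)$. The square \eqref{eq:square} is a pushout of spaces, so its vertical maps have the same stable fiber. The map $H_*E\to H_*Z$ is onto by the Leray--Hirsch theorem, and therefore so is its stable base change $H_*X'\to H_*X$. Thus $N$ preserves both vertical fiber sequences, and (M2) follows by pasting.
\end{proof}

\section{Homotopy invariance}\label{sec:htpy}

The first lemma is a simple form of the commutator argument behind the $\P^1$-homotopy invariance of \cite{AHI25}.

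\begin{lemma}\label{lm:points}
Let $M\colon\An\to\sC$ be symmetric monoidal and satisfy \textup{(M3)}. Then the points $0,1\in\P^1$ induce homotopic maps $\one\to M(\P^1)$.
\end{lemma}

\begin{proof}
The affine group of $\R$ acts on the pair $(\P^1,\infty)$, hence on $T$. Since $T$ is invertible, the group $\pi_0\operatorname{Aut}(T)\cong\pi_0\operatorname{Aut}(\one)$ is abelian. The translation $t(x)=x+1$ is the commutator $dtd^{-1}t^{-1}$, where $d(x)=2x$, so it acts on $T$ as the identity. As $t(0)=1$, our two maps agree after projection to $T$. They also agree after projection to $M(pt)=\one$, and $M(\P^1)\simeq\one\oplus T$.
\end{proof}

In contrast to algebraic geometry, there are nonconstant maps from $\P^1$ to the affine line. This will turn Lemma~\ref{lm:points} into full homotopy invariance.

For an analytic manifold $Y$, compact or not, let $h_Y$ be the presheaf on $\An$ of analytic maps to $Y$. For an open set $U\subset\R^N$, let $U_n\subset U^{n+1}$ be the open set of tuples whose convex hull lies in $U$. These form a simplicial manifold $U_\bullet$ with $U_0=U$.

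\begin{lemma}\label{lm:affine}
For $X\in\An$, the natural map $|h_{U_\bullet}(X)|\to\Map(X,U)$ to the space of continuous maps, given by affine simplices, is a weak equivalence.
\end{lemma}

\begin{proof}
The space $\Omega=\Map(X,U)$ is open in the Banach space of continuous maps $X\to\R^N$. Let $J$ be the poset of nonempty convex open subsets of $\Omega$. For $\Omega'\in J$, let $K(\Omega')\subset h_{U_\bullet}(X)$ consist of the simplices with vertices in $\Omega'$. Its $n$-simplices are all $(n+1)$-tuples of analytic maps in $\Omega'$. Such maps exist by density, so $K(\Omega')$ is contractible.

For a given simplex of $h_{U_\bullet}(X)$, the members of $J$ containing it form a nonempty poset closed under finite intersections, hence a contractible one. Therefore $h_{U_\bullet}(X)$ is the homotopy colimit of the $K(\Omega')$ over $J$. The same holds for points of $\Omega$, so $\Omega$ is the homotopy colimit of the contractible spaces $\Omega'$ by \cite[Theorem A.3.1]{Lu17}. The map of the lemma is induced by the equivalences $|K(\Omega')|\to\Omega'$.
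\end{proof}

\begin{theorem}\label{thm:htpy}
Let $\Pi\colon\An\to\Sf$ send a manifold to its homotopy type. Restriction along $\Pi$ is fully faithful on symmetric monoidal functors to $\sC$. Its essential image contains every symmetric monoidal functor satisfying \textup{(M3)}.
\end{theorem}

\begin{proof}
Write $\sP$ for presheaves of spaces. Let $\Pi_!\colon\sP(\An)\to\sP(\Sf)$ be the colimit preserving symmetric monoidal extension of $\Pi$. Its right adjoint $\Pi^*$ also preserves colimits. Let $\Phi$ be either $\Pi_!$ or the extension $M_!\colon\sP(\An)\to\sC$ of a symmetric monoidal functor $M$ satisfying (M3). In both cases the points $0,1$ induce homotopic maps $\Phi(h_{pt})\to\Phi(h_{\P^1})$. We claim that $\Phi$ inverts the unit $F\to\Pi^*\Pi_!F$ for every presheaf $F$.

Put $\varphi(x)=\bigl(2x/(1+x^2)\bigr)^2$. This is an analytic function $\P^1\to[0,1]$ with $\varphi(0)=0$ and $\varphi(1)=1$. The map
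\[
U_n\times\P^1\to U_n,\qquad \bigl((u_i)_i,x\bigr)\mapsto\bigl(u_i+\varphi(x)(u_0-u_i)\bigr)_i
\]
is the identity at $x=0$ and a retraction onto the diagonal at $x=1$. Hence $\Phi$ inverts the diagonal $h_U\to h_{U_n}$ for all $n$. By Lemma~\ref{lm:affine}, $\Phi$ inverts $h_U\to\Map(-,U)$. Passing to retracts, it inverts $h_Y\to\Map(-,Y)=\Pi^*\Pi_!h_Y$ for $Y\in\An$. The claim follows by taking colimits.

The claim for $\Phi=\Pi_!$ shows that the counit $\Pi_!\Pi^*G\to G$ is an equivalence for $G=\Pi_!h_Y$. These objects generate $\sP(\Sf)$ under colimits and retracts, so $\Pi^*$ is fully faithful. Thus $\Pi_!$ is a symmetric monoidal localization. By \cite[Proposition 4.1.7.4]{Lu17}, restriction along $\Pi_!$ is fully faithful on symmetric monoidal functors, and its image consists of the functors inverting the units. The claim for $\Phi=M_!$ finishes the proof.
\end{proof}

\section{Extension to finite spectra}\label{sec:spectra}

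In this section and the next we fix a motivic functor $M\colon\An\to\sC$. By Theorem~\ref{thm:htpy} we regard $M$ as a symmetric monoidal functor on $\Sf$. It preserves finite coproducts, since finite spaces are retracts of manifolds.

Let $Z$ be a finite space, $V$ a vector bundle of positive rank on $Z$ with sphere bundle $S(V)$, and $g\colon S(V)\to W$ a map to a finite space. We form the square
\begin{equation}\label{eq:hblow}
\vcenter{\xymatrix{\P(V)\ar[r]\ar[d]&W\sqcup_{S(V)}\P(V)\ar[d]\\ Z\ar[r]&W\sqcup_{S(V)}Z.}}
\end{equation}
A blow-up square has this form, with $V$ the normal bundle and $W$ the complement of the center.

\begin{lemma}\label{lm:hblow}
The functor $M$ sends \eqref{eq:hblow} to a cocartesian square.
\end{lemma}

\begin{proof}
We first realize \eqref{eq:hblow} as the blow-up square of a noncompact smooth manifold. We may assume that $Z$ is a smooth manifold, that $V$ is a smooth Euclidean bundle, and that $W$ is open in $\R^m$. Embed the total space of $V$ in $\R^a$, with tubular neighborhood $p\colon O\to V$, and put $\rho(o)=|p(o)|^2$. Choose continuous maps $\bar g\colon O\to\R^m$ and $\epsilon\colon O\to\R_{>0}$ with the following property: if $\rho(o)\ge\frac12$, then $\bar g(o)=g(p(o)/|p(o)|)$, and the ball of radius $\epsilon(o)$ around this point lies in $W$. Define open subsets of $\R^a\times\R\times\R^m$ by
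\begin{align*}
X_1&=\{(o,t,w)\mid o\in O,\ |t-\rho(o)|<\tfrac12,\ |w-\bar g(o)|<\epsilon(o)\},\\
X_2&=\R^a\times(1,\infty)\times W.
\end{align*}
Put $X=X_1\cup X_2$, and let $Z'\subset X_1$ be the submanifold $\rho=0$. It does not meet $X_2$, so it is closed in $X$.

The projection $X_1\to O$ has convex fibers. It identifies $Z'\subset X_1$, up to homotopy, with the zero section of $V$, and the blow-up of $X_1$ along $Z'$ with $\P(V)$. The intersection $X_1\cap X_2=X_1\cap\{t>1\}$ projects with convex fibers onto $\{\rho>\frac12\}\simeq S(V)$, and its inclusion in $X_2\simeq W$ is $g$. So the blow-up square of $(X,Z')$ is equivalent to \eqref{eq:hblow}.

Now exhaust $X$ by compact submanifolds $X^{(i)}$ of codimension zero whose boundaries are transverse to $Z'$. The blow-up square of $(X^{(i)},Z'\cap X^{(i)})$ is a retract of the blow-up square of its double, by the folding map. The double is diffeomorphic to an analytic pair, so $M$ sends these squares to cocartesian squares by (M2). Extend $M$ to all spaces by filtered colimits, and pass to the colimit over $i$.
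\end{proof}

For a finite pointed space $K$ put $\tM(K)=M(K)/M(*)$. This functor is lax symmetric monoidal for the smash product, naturally in $M$. Indeed, the forgetful functor $\Sf_*\to\Sf$ is lax symmetric monoidal, being right adjoint to $X\mapsto X_+$. Moreover $F\mapsto F/F(*)$ is a localization of the category of functors $\Sf_*\to\sC$ compatible with Day convolution, because the constant functors form a tensor ideal. The unit $X\to X_+$ gives a monoidal transformation
\begin{equation}\label{eq:unit}
M(X)\to\tM(X_+),
\end{equation}
which is an equivalence by (M1). Note that $\tM(S^1)=T$.

\begin{lemma}\label{lm:wedge}
The functor $\tM$ is symmetric monoidal and preserves wedges.
\end{lemma}

\begin{proof}
Let $Z\to Y$ be a map of finite spaces. Apply Lemma~\ref{lm:hblow} with $V$ trivial of rank two, $W=Y\sqcup_Z(Z\times S^1)$, and $g$ the canonical map from $S(V)=Z\times S^1$. The right hand column of \eqref{eq:hblow} becomes $Y\sqcup_Z(Z\times\P^1)\to Y$. So $M$ makes the lower square in
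\[
\xymatrix{Z\ar[r]\ar[d]&Y\ar[d]\\ Z\times\P^1\ar[r]\ar[d]&Y\sqcup_Z(Z\times\P^1)\ar[d]\\ Z\ar[r]&Y}
\]
cocartesian. The vertical composites are identities, so by pasting the same holds for the upper square. Taking first $Y=*$, and then $Y$ pointed and $Z\to Y$ constant, we obtain equivalences
\begin{align}
T\otimes\tM(Z_+)&\xrightarrow{\simeq}\tM(\Sigma Z_+),\label{eq:susp}\\
\tM(Y)\oplus\tM(\Sigma Z_+)&\xrightarrow{\simeq}\tM(Y\vee\Sigma Z_+).\label{eq:vee}
\end{align}

Let $K$ be pointed. By (M1), $\tM$ sends $S^0\to K_+\to K$ to a cofiber sequence. The suspension of this sequence splits as $\Sigma K_+\simeq\Sigma K\vee S^1$, so $\tM$ also sends it to a cofiber sequence, by \eqref{eq:vee} with $Z=*$. Together with \eqref{eq:susp}, this shows that the structure map $T\otimes\tM(K)\to\tM(\Sigma K)$ is an equivalence.

Since $T$ is invertible, whether the maps
\[
\tM(Y)\oplus\tM(K)\to\tM(Y\vee K),\qquad \tM(Y)\otimes\tM(K)\to\tM(Y\wedge K)
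\]
are equivalences is unaffected by suspending both $Y$ and $K$. As $\Sigma Y$ and $\Sigma K$ are retracts of $\Sigma Y_+$ and $\Sigma K_+$, we may replace $Y,K$ by $\Sigma Y_+,\Sigma K_+$. The first map is then an equivalence by \eqref{eq:vee}. For the second we may further replace them by $Y_+,K_+$, and the claim follows from \eqref{eq:unit} because $M$ is symmetric monoidal.
\end{proof}

The category $\Spf$ is the colimit of the sequence of suspension functors on $\Sf_*$. By \cite[\S\S2.1--2.2]{Ro15}, it is the symmetric monoidal $\infty$-category obtained from $\Sf_*$ by inverting $S^1$. This gives the following.

\begin{corollary}\label{cor:N}
The functor $\tM$ extends uniquely to a symmetric monoidal functor $N\colon\Spf\to\sC$. It preserves finite sums, and $N(\Sigma P)\simeq T\otimes N(P)$.
\end{corollary}

\section{The category $\SH$}\label{sec:main}

We now prove that $N$ is $H$-exact. We omit $\Sigma^\infty$ from the notation, and write $Z^\xi$ for the Thom spectrum of a virtual bundle $\xi$ on $Z$.

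\begin{definition}
A map $q\colon Q\to P$ of finite spectra, with fiber $A$, is \emph{good} if $N$ sends $A\to Q\to P$ to a cofiber sequence. Let $\sD$ be the class of maps all of whose base changes are good. We call $q$ a \emph{cover} if there is a map $s$ with target $Q$ such that $(qs)\wedge K\in\sD$ for every finite spectrum $K$.
\end{definition}

By pasting, $q\in\sD$ if and only if $N$ sends every cartesian square with side $q$ to a cartesian square. Hence $\sD$ is closed under base change and composition. By Corollary~\ref{cor:N} it is closed under shifts and direct summands, and it contains the split epimorphisms.

\begin{lemma}\label{lm:cover}
Covers are good. They are closed under composition, shifts and smash product with finite spectra. If $qq'$ is a cover, then so is $q$.
\end{lemma}

\begin{proof}
Suppose that $qs\colon P'\to P$ lies in $\sD$. Then $N$ preserves the cartesian square formed by $q$ and $qs$. The base change $Q\times_PP'\to P'$ of $q$ has a section, so it is good. By pasting, $q$ is good.

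Let $q_1$ and $q_2$ be composable covers, with auxiliary maps $s_1$ and $s_2$. Base change $q_2s_2$ along $s_1$ and compose with $q_1s_1$. The resulting map factors through $q_1q_2$, and its smash product with any $K$ lies in $\sD$. The remaining assertions are immediate.
\end{proof}

\begin{lemma}\label{lm:section}
Let $Z$ be a finite space, $V$ a vector bundle on $Z$ with a nowhere vanishing section, and $\xi$ a virtual bundle on $Z$. Then the map $\P(V\oplus\R)^\xi\to Z^{V\oplus\xi}$ collapsing the hyperplane at infinity is a cover.
\end{lemma}

\begin{proof}
For a map of finite spectra $g\colon S(V)_+\to A$, let $\square_g$ be the stable analog of \eqref{eq:hblow}, with right hand column
\[
b_g\colon A\sqcup_{S(V)_+}\P(V)_+\to A\sqcup_{S(V)_+}Z_+ .
\]

We first show that $N(\square_g)$ is cocartesian. For large $k$, the map $\Sigma^kg$ comes from a map of finite pointed spaces $S^k\wedge S(V)_+\to K$. Composing with the collapse gives $g'\colon S^k\times S(V)\to K$. Under the stable splittings $S^k_+\simeq S^k\oplus S^0$ and $K_+\simeq K\oplus S^0$, the map $g'_+$ is the direct sum of $\Sigma^kg$ and the projection $S(V)_+\to S^0$. Thus $\Sigma^k\square_g$ is a summand of the square \eqref{eq:hblow} attached to $g'$ and the base $S^k\times Z$. Now apply Lemma~\ref{lm:hblow}.

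The left hand column $\P(V)_+\to Z_+$ of $\square_g$ has a section, so it is good. By pasting, every $b_g$ is good.

Let $\beta$ be the map $b_g$ for $A=0$. Its target is $\Th(V)=Z_+/S(V)_+$, and each $b_g$ is a base change of $\beta$. Conversely, let $P\to\Th(V)$ be any map of finite spectra, with fiber $A$. The zero section $Z_+\to\Th(V)$ is null because $V$ has a nowhere vanishing section, so it lifts to $P$. On fibers over $\Th(V)$ the lift induces a map $g\colon S(V)_+\to A$ with $P\simeq A\sqcup_{S(V)_+}Z_+$, and the base change of $\beta$ to $P$ is $b_g$. Hence $\beta$, and with it every $b_g$, lies in $\sD$.

Take for $g$ the projection $S(V)_+\to Z_+$. Then $b_g$ is the map from $\P(V\oplus\R)$ to the fiberwise one-point compactification of $V$. Collapsing the section at infinity of the latter is a split epimorphism of spectra. So the collapse $c_V\colon\P(V\oplus\R)_+\to\Th(V)$ lies in $\sD$.

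Finally, after a shift we may take $\xi$ to be a vector bundle. Let $K$ be a finite space, and apply the last conclusion to the pullback of $V$ to $S(\xi\oplus\R)\times K$. The resulting collapse map has as a stable summand the smash product of $K_+$ with the map of the lemma. Every finite spectrum is a summand of a shift of some $K_+$, so the lemma follows.
\end{proof}

For a closed connected manifold $B$ and a virtual bundle $\xi$, the \emph{top cell map} $B^\xi\to S^{\dim B+\operatorname{rk}\xi}$ is the collapse onto a small ball. It is well defined up to homotopy and sign. A \emph{Bott tower} is a manifold obtained from a point by repeatedly forming $\P(L\oplus\R)$, with $L$ a line bundle. We call a virtual bundle \emph{split} if it is an integral combination of line bundles.

\begin{lemma}\label{lm:Bott}
If $B$ is a Bott tower and $\xi$ is split, the top cell map of $B^\xi$ is a cover.
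\end{lemma}

\begin{proof}
We use induction on $\dim B$, the case of a point being trivial. Write $B=\P(L\oplus\R)$ over a Bott tower $B'$. A line bundle on $B$ has the form $\lambda$ or $\lambda\otimes\sO(1)$ with $\lambda$ pulled back from $B'$. Hence
\[
\xi=U\otimes\sO(1)+\xi'\quad\text{in }KO(B),
\]
with $U$ and $\xi'$ split on $B'$. For any line bundle $\mu$ on $B$, the class $\mu-1$ is torsion in $KO(B)$. Adding suitable multiples of the classes $\lambda\otimes\sO(1)-1$, we may therefore assume that $U$ is an actual sum of line bundles, one of them trivial.

Put $V=L\oplus U$ and consider the open inclusions over $B'$
\[
\P(V\oplus\R)\ \supset\ \P(V\oplus\R)\smallsetminus\P(U)\ \supset\ \P(V\oplus\R)\smallsetminus\P(V).
\]
The middle space is the total space of $U\otimes\sO(1)$ over $B$, and the last is the total space of $V$. We get collapse maps
\[
\P(V\oplus\R)^{\xi'}\to B^\xi\to (B')^{V\oplus\xi'}.
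\]
Their composite is a cover by Lemma~\ref{lm:section}, so the second map is a cover. The top cell map of $(B')^{V\oplus\xi'}$ is a cover by induction. Composing these two covers gives the top cell map of $B^\xi$.
\end{proof}

The next lemma is a form of the Bott--Samelson resolution.

\begin{lemma}\label{lm:BS}
Let $G$ be the Grassmannian of $n$-planes in $\R^{m+n}$, with tautological bundle $\gamma$ and quotient bundle $\gamma^\perp$. There are a Bott tower $B$ and a map $B\to G$ which is a diffeomorphism over a nonempty open set, such that $\gamma$ and $\gamma^\perp$ pull back to sums of line bundles.
\end{lemma}

\begin{proof}
Let $E=L_1\oplus\dots\oplus L_r$ be a sum of line bundles on a Bott tower. Put $\ell_1=L_1$, and choose successively lines $\ell_j\subset\ell_{j-1}\oplus L_j$. The space of these choices is a Bott tower, which maps to $\P(E)$ by $\ell_r$. This map is a diffeomorphism over the set of lines with nonzero projection to $L_1$, since $\ell_j$ is then the projection of $\ell_r$ to the first $j$ summands. The bundle $E/\ell_r$ is the sum of the line bundles $(\ell_{j-1}\oplus L_j)/\ell_j$.

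Now consider flags $0=S_0\subset S_1\subset\dots\subset S_n$ with $\dim S_i=i$ and $S_i\subset\R^{m+i}$. Sending such a flag to $S_n$ is a diffeomorphism over a dense open subset of $G$, with inverse $S_i=S_n\cap\R^{m+i}$. The choice of $S_i$ is the choice of a line in $\R^{m+i}/S_{i-1}\cong(\R^{m+i-1}/S_{i-1})\oplus\R$. Apply the first paragraph to this bundle for $i=1,\dots,n$ in turn. At each stage $S_i$ and $\R^{m+i}/S_i$ become sums of line bundles, as required.
\end{proof}

\begin{theorem}\label{thm:exact}
Every map of finite spectra which is onto on mod $2$ homology is a cover. In particular, $N$ is $H$-exact.
\end{theorem}

\begin{proof}
Let $q\colon Q\to P$ be such a map, and let $\delta\colon P\to C$ be its cofiber. Since $\delta$ is zero on homology, the composite $P\to C\to C\wedge H\F$ is null. By Thom's theorem \cite{Th54}, $MO$ is a sum of shifts of $H\F$, and its unit factors through the bottom summand. So $P\to C\wedge MO$ is null. The spectrum $MO$ is the filtered colimit of the Thom spectra $G^{\gamma-n}$ of Grassmannians. As $P$ is finite, $P\to C\wedge G^{\gamma-n}$ is null for some $G$.

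By Atiyah duality \cite{At61}, the dual of $G^{\gamma-n}$ is $G^\xi$ with $\xi=n-\gamma-TG$, and the dual of the unit $S^0\to G^{\gamma-n}$ is the top cell map $t\colon G^\xi\to S^0$. Therefore $\delta\circ(P\wedge t)$ is null, which means that $P\wedge t$ factors through $q$.

Let $B\to G$ be as in Lemma~\ref{lm:BS}. Since $TG=\operatorname{Hom}(\gamma,\gamma^\perp)$, the pullback of $\xi$ to $B$ is split. The composite $B^\xi\to G^\xi\to S^0$ is the top cell map of $B^\xi$, so it is a cover by Lemma~\ref{lm:Bott}. By Lemma~\ref{lm:cover}, the maps $t$, $P\wedge t$ and $q$ are covers, and $q$ is good.
\end{proof}

\begin{theorem}\label{thm:Main}
The functor $X\mapsto\nu\Sigma^\infty_+X$ induces a symmetric monoidal equivalence $\SH\simeq\Syn$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:Syn}, it suffices to show for every $\sC$ that the functor $N\mapsto N\circ\Sigma^\infty_+$ of Lemma~\ref{lm:easy}, from $H$-exact symmetric monoidal functors to motivic functors, is an equivalence. By Theorem~\ref{thm:htpy}, we may identify motivic functors with their extensions to $\Sf$. By the universal property used in Corollary~\ref{cor:N}, we may identify symmetric monoidal functors on $\Spf$ with their restrictions to $\Sf_*$.

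Theorem~\ref{thm:exact} shows that $M\mapsto\tM$ is a functor in the opposite direction. One composite is equivalent to the identity by \eqref{eq:unit}. For the other, the counit $K_+\to K$ gives a monoidal transformation $N(K_+)/N(S^0)\to N(K)$, natural in $N$. It is an equivalence because $S^0\to K_+\to K$ is stably split.
\end{proof}

From now on we identify $\SH$ with $\Syn$, so that $T^w=\nu S^w$. There is a canonical map $\tau\colon\Sigma T^{-1}\to\one$. The results of \cite[\S4]{Ps23} and \cite[Theorem 9.19]{BHS23} on this map now read as follows.

\begin{corollary}\label{cor:Adams}
Let $X\in\An$.
\begin{enumerate}
\item Inverting $\tau$ in $\SH$ gives the category of spectra, and takes $M(X)$ to $\Sigma^\infty_+X$. Two objects of $\An$ have equivalent motives in $\SH$ if and only if they have the same stable homotopy type.
\item Modules over $\one/\tau$ embed fully faithfully in the stable category of comodules over the dual Steenrod algebra, and $M(X)/\tau$ corresponds to $H_*X$.
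\item Up to reindexing, the $\tau$-Bockstein spectral sequence of $M(X)$ is the mod $2$ Adams spectral sequence of $\Sigma^\infty_+X$.
\end{enumerate}
\end{corollary}

\section{Mixed motives}\label{sec:motives}

We begin by extending $M$ to singular spaces. A \emph{real analytic space} is a Hausdorff ringed space locally defined by finitely many analytic functions on an open subset of $\R^n$. A compact one is a closed subspace of some $\R^N$ \cite{ABT79}, hence of a sphere. By a \emph{tower} we mean a finite composite of blow-ups in $\An$ with smooth centers of positive codimension. We use Hironaka's principalization theorem in the form of \cite[Theorem 1.10]{BM97}: a nonzero coherent ideal on a connected $Q\in\An$ becomes the ideal of a divisor with simple normal crossings on a tower whose centers lie over its zero set.

\begin{definition}
For a compact real analytic space $X$, let $h_X$ be the presheaf on $\An$ of morphisms to $X$, and put
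\[
M(X)=M_!(h_X)=\colim_{Q\to X,\ Q\in\An}M(Q)\in\SH.
\]
A \emph{compactified space} is a pair $(\bar X,\partial X)$ consisting of a compact real analytic space and a closed subspace. We write $X=\bar X\smallsetminus\partial X$ and $M^c(X)=M(\bar X)/M(\partial X)$.
\end{definition}

\begin{definition}
Consider a square \eqref{eq:square} of compact real analytic spaces, in which $Z\subset X$ is a closed subspace and $E$ is its preimage. We call it a \emph{modification square} if $X'\to X$ is bijective over $X\smallsetminus Z$ and the following holds: every morphism from a connected $Q\in\An$ to $X$ whose image is not contained in $Z$ lifts to $X'$ after composition with a tower.
\end{definition}

By principalization and the universal property of blowing up, any finite composite of blow-ups with centers over $Z$ gives a modification square. By the identity principle, so does a union $X=X'\cup Z$ of closed subspaces. By the Chow--Hironaka lemma, so does any proper morphism of complete real algebraic varieties which is an isomorphism outside $Z$.

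The proof of the next lemma follows the pattern of Voevodsky's descent theorem \cite{Vo10}.

\begin{lemma}\label{lm:mod}
The functor $M$ sends modification squares to cocartesian squares.
\end{lemma}

\begin{proof}
Call a sieve on $Q\in\An$ covering if every morphism $Q'\to Q$ with $Q'$ nonempty and connected belongs to the sieve after composition with a tower. A tower over a connected manifold is connected, and towers compose, so this is a Grothendieck topology. Every manifold is covered by its components.

For a modification square, $h_E\to h_{X'}$ is injective, so the pushout $h_{X'}\sqcup_{h_E}h_Z$ is a presheaf of sets. Its map to $h_X$ is locally surjective by definition. It is injective on connected $Q$: if $Q\to X$ does not land in $Z$, then the preimage of $Z$ is nowhere dense, so two lifts to $X'$ agree. Thus modification squares become cocartesian after sheafification. It remains to show, for each $Y\in\SH$, that $F=\map(M(-),Y)$ is a hypercomplete sheaf of spectra.

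Let $F'$ be the fiber of the map from $F$ to its hypersheafification. Source and target both send finite coproducts to products and blow-up squares in $\An$ to cartesian squares; for the target this follows from the previous paragraph. So $F'$ has these properties too, and its homotopy sheaves vanish.

We show that $F'(Q)=0$ by induction on $\dim Q$. We may take $Q$ connected. An element of $\pi_iF'(Q)$ vanishes on some tower $\widetilde Q\to Q$. The centers and exceptional divisors of the tower have smaller dimension, so $F'(Q)\to F'(\widetilde Q)$ is an equivalence by the induction hypothesis. Hence the element is zero.
\end{proof}

In particular, $M^c(X)$ is unchanged when $\bar X$ is modified along $\partial X$. This is the sense in which we take two compactifications to be equivalent. It includes any two algebraic compactifications of a real variety.

\begin{lemma}\label{lm:unique}
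For every compact real analytic space $X$, the motive $M(X)$ is compact. Let $\Phi$ be a colimit preserving functor from $\SH$ to a presentable stable $\infty$-category. Then $\Phi M$ is the only extension of $\Phi M|_{\An}$ to compact real analytic spaces which sends modification squares to cocartesian squares.
\end{lemma}

\begin{proof}
Let $\Psi$ be another such extension. The colimit defining $M(X)$ gives a natural map $\Phi M(X)\to\Psi(X)$. Consider the class of spaces $X$ for which this map is an equivalence and $M(X)$ is compact. It contains $\An$. By Lemma~\ref{lm:mod}, if it contains three corners of a modification square then it contains the fourth.

By induction on the number of components, the class contains every simple normal crossing divisor in a compact manifold. The analytic structure on the divisor is immaterial, since a surjective closed embedding gives a modification square with $Z=\emptyset$. Now embed an arbitrary $X$ as a proper closed subspace of $S^N$ and principalize its ideal. This yields a modification square whose corners are $X$, $S^N$, a tower over $S^N$, and a simple normal crossing divisor in that tower. So $X$ is in the class.
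\end{proof}

We turn to the zero slice. Let $\SHe\subset\SH$ be the localizing subcategory generated by the $M(X)$, $X\in\An$. By definition, $\one\to s_0(\one)$ is the map whose fiber lies in $T\otimes\SHe$ and whose target is right orthogonal to $T\otimes\SHe$. Since $s_0(\one)$ is the localization of the unit of $\SHe$ with respect to a tensor ideal, it has a unique commutative algebra structure.

\begin{definition}
We let $\DM$ be the category of $s_0(\one)$-modules in $\SH$. The \emph{motive} in $\DM$ of a compactified space $X$ is $s_0(\one)\otimes M^c(X)$.
\end{definition}

Let $\Fil$ be the symmetric monoidal $\infty$-category of diagrams
\[
\cdots\to F_{w+1}\to F_w\to F_{w-1}\to\cdots
\]
of $H\F$-modules. It is the derived category of graded $\F[\tau]$-modules, where $\tau$ acts by the transition maps and lowers the weight $w$ by one. The functor sending a finite spectrum $P$ to its canonical filtration $F_w=(H\F\wedge P)_{\ge w}$ is $H$-exact, and it is symmetric monoidal by the K\"unneth formula. It therefore extends to a colimit preserving symmetric monoidal functor
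\[
\sW\colon\SH\to\Fil.
\]

\begin{theorem}\label{thm:DM}
The zero slice $s_0(\one)$ is the synthetic spectrum $P\mapsto\map(P,H\F)_{\ge0}$, that is, $\nu H\F$. The functor $\sW$ induces a symmetric monoidal equivalence $\DM\simeq\Fil$.
\end{theorem}

\begin{proof}
The object $\sW(T^w)$ is $\Sigma^wH\F$ in weights at most $w$ and zero in higher weights. These objects are compact generators of $\Fil$, and each $\sW(\nu P)$ is a finite sum of them. Hence the right adjoint $R$ of $\sW$ is conservative and preserves colimits. It satisfies the projection formula because $\SH$ is generated by dualizable objects. By the monoidal Barr--Beck theorem \cite[Proposition 5.29]{MNN17}, $\sW$ identifies $\Fil$ with the category of modules over $H=R(\one)$.

Forgetting the filtration gives a natural map
\[
H(P)=\map_{\Fil}(\sW\nu P,\one)\to\map(P,H\F).
\]
On a summand $\sW(T^w)$ of $\sW\nu P$, this map is an equivalence if $w\le0$, and its source is zero if $w>0$. So $H(P)=\map(P,H\F)_{\ge0}$. It remains to identify $H$ with $s_0(\one)$.

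We claim that if $P$ is a finite cell spectrum with all cells in dimensions at least $m$, then $\nu P$ lies in the thick subcategory generated by the $T^w$ with $w\ge m$. Write $P=P'\cup e^n$, and argue by induction on the number of cells. If the attaching map is zero on homology, then $P'\to P\to S^n$ is $H$-exact. Otherwise $S^{n-1}\to P'\to P$ is $H$-exact, and $n-1\ge m$ because $H_{n-1}P'\ne0$. In both cases the claim follows.

Thus $T\otimes\SHe$ is generated by the $T^w$ with $w\ge1$, and $H$ is right orthogonal to these. Write $H\F$ as the union of finite subcomplexes $P_\alpha$, each having the unit $S^0$ as its only cell of dimension at most zero. The formula for $H(P)$ gives $H=\colim\nu P_\alpha$. The sequences $S^0\to P_\alpha\to P_\alpha/S^0$ are $H$-exact, so the cofiber of $\one\to H$ is $\colim\nu(P_\alpha/S^0)$. By the claim, it lies in $T\otimes\SHe$.
\end{proof}

So the $\F$-linearity in Totaro's question is forced: we did not choose coefficients, and $2$ vanishes in the zero slice.

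\begin{definition}
Let $\MM$ be the abelian category of finitely generated graded $\F[\tau]$-modules. By Theorem~\ref{thm:DM}, the compact objects of $\DM$ form $D^b(\MM)$. For a compactified space $X$, the object $\sW M^c(X)$ is compact by Lemma~\ref{lm:unique}. Its $n$th homology module is the \emph{mixed motive} $h_n(X)\in\MM$.
\end{definition}

Recall that the weight spectral sequence of \cite{To02} is constructed by the method of \cite{GN02}; the details for varieties are in \cite[\S1]{MP11}. One equips the chains of a compact manifold with the canonical filtration, extends to compact spaces by excision for modifications, and extends to compactified spaces by taking cones. The result is the \emph{weight complex}. We index its spectral sequence homologically, with
\[
E^2_{p,q}=H_{p+q}(F_q/F_{q+1}),\qquad d^r\colon E^r_{p,q}\to E^r_{p-r,q+r-1}.
\]
For a compact space with a cubical hyperresolution $X^{(\bullet)}$, this is the spectral sequence with $E^1_{p,q}=H_q(X^{(p)})$, from the second page on.

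\begin{theorem}\label{thm:weights}
Let $X$ be a compactified real analytic space.
\begin{enumerate}
\item The filtered complex $\sW M^c(X)$ is the weight complex of $X$. The motive of $X$ in $\DM$ is isomorphic to $\bigoplus_nh_n(X)[n]$.
\item The space $\colim_{w\to-\infty}h_n(X)_w$ is dual to $H^n_c(X,\F)$, and its filtration by the images of the $h_n(X)_w$ is dual to the weight filtration.
\item Each $h_n(X)$ is a finite sum of modules $\F[\tau]$ and $\F[\tau]/\tau^{r-1}$, $r\ge2$. In $h_{p+q}(X)$, the number of summands $\F[\tau]$ generated in weight $q$ is $\dim E^\infty_{p,q}$. The number of summands $\F[\tau]/\tau^{r-1}$ generated in weight $q$ is the rank of the differential $d^r$ with target $E^r_{p,q}$.
\end{enumerate}
In particular, two compactified spaces have isomorphic motives in $\DM$ if and only if their weight spectral sequences are isomorphic from $E^2$ on.
\end{theorem}

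\begin{proof}
On $\An$, the functor $\sW M$ is the canonical filtration on chains. By Lemmas~\ref{lm:mod} and \ref{lm:unique}, it is the unique extension of this functor satisfying excision for modifications, and $\sW M^c(X)$ is the corresponding cone. This is the first assertion of (1). The second holds because $\F[\tau]$ is a graded principal ideal domain, so that every complex of graded modules is the sum of its homology modules.

Compact analytic pairs are triangulable, and a modification is a relative homeomorphism. So singular chains send modification squares to cocartesian squares. Apply Lemma~\ref{lm:unique} to the functor $\Phi=\colim_w\sW$. It shows that the complex underlying $\sW M^c(X)$ is $C_*(\bar X,\partial X)$, whose homology is dual to $H^*_c(X,\F)$. Together with (1) this gives (2).

The decomposition in (3) is the structure theorem for finitely generated graded $\F[\tau]$-modules. A free summand of $h_{p+q}(X)$ generated in weight $q$ contributes to the spectral sequence one class in bidegree $(p,q)$, which survives. A summand $\F[\tau]/\tau^{r-1}$ generated in weight $q$ is the cone of $\tau^{r-1}$ between two free modules of rank one. It contributes one class in bidegree $(p,q)$ and one in bidegree $(p+r,q-r+1)$, joined by $d^r$. This proves (3).

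Finally, the motive determines the spectral sequence by (1), and the spectral sequence determines the motive by (1) and (3).
\end{proof}

\begin{remark}
We have $h_n(X)_w=[\Sigma^{n-w}T^w,\nu H\F\otimes M^c(X)]$. A stable cohomology operation of degree $i$ induces a map $\nu H\F\to T^i\otimes\nu H\F$, and hence maps $h_n(X)_w\to h_{n-i}(X)_{w-i}$ commuting with $\tau$. So the Steenrod algebra acts on $\bigoplus_nh_n(X)$. The action is already determined by $M^c(X)\in\SH$.
\end{remark}

\begin{remark}
Totaro \cite[\S2]{To02} compares two circles meeting in a point with a nodal curve obtained by identifying two points of one circle. These spaces are homeomorphic. Lemmas~\ref{lm:points} and \ref{lm:mod} give their motives as $\one\oplus T\oplus T$ and $\one\oplus T\oplus\Sigma\one$ respectively. The two motives become equivalent after inverting $\tau$, but they are not isomorphic in $\DM$.
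\end{remark}

\end{document}
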